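\documentclass[12pt,reqno]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\oE}{\omega_{Euc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title[Compactness on the closed K\"ahler cone]{Compactness of ALE scalar-flat K\"ahler surfaces\\ up to the boundary of the K\"ahler cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
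\begin{abstract}
We prove that the scalar-flat K\"ahler ALE metrics on a minimal ALE K\"ahler surface satisfy a uniform isoperimetric inequality as long as their classes stay bounded, even if the classes approach the boundary of the K\"ahler cone. Any such sequence subconverges to an orbifold metric on the surface obtained by contracting the curves whose area tends to zero. This removes the non-collapsing hypothesis from the compactness theorem of Han and Viaclovsky, and extends that theorem to the closed cone. On the minimal resolution of $\CC^2/\Gamma$ the inequality is uniform on the whole cone. In general it is not: for each group $\frac1n(1,1)$ with $n\geq4$, we find a Stein surface on which the Sobolev constant is unbounded.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\begin{definition}
Let $\Gamma\subset{\rm U}(2)$ be a finite group acting freely on $S^3$. A complete K\"ahler surface $(X,J,g_0)$ is \emph{ALE of order $\mu$}, with group $\Gamma$, if the complement of a compact set is identified with the exterior of a ball in $\CC^2/\Gamma$ so that the $k$th derivatives of $g_0-g_{Euc}$ and $J-J_{Euc}$ are $O(r^{-\mu-k})$ for all $k\geq 0$. It is \emph{minimal} if it contains no $(-1)$-curve.
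\end{definition}

We fix $-2<\delta_0<-1$, take $\mu=-\delta_0$, and abbreviate ``scalar-flat K\"ahler'' to SFK. The weighted spaces $C^{k,\alpha}_{\delta}$ and $C^\infty_\delta$ are the usual ones, as in \cite{HV2}.

\begin{definition}
Let $\cP$ be the set of K\"ahler forms $\omega$ on $(X,J)$ with $\omega-\omega_0\in C^\infty_{\delta_0}$. The \emph{K\"ahler cone} $\KK\subset H^2(X,\RR)$ is the set of their classes.
\end{definition}

\begin{definition}
The \emph{isoperimetric constant} $C_I(g)$ and the \emph{Sobolev constant} $C_S(g)$ are the least constants such that, for all $v\in C^\infty_c(X)$,
\[
\|v\|_{L^{4/3}}\leq C_I\|dv\|_{L^1},\qquad \|v\|_{L^4}\leq C_S\|dv\|_{L^2}.
\]
\end{definition}

One has $C_S\leq 3C_I$. A bound on $C_S$ gives $\Vol B_s(x)\geq cs^4$ for all $x$ and all $s>0$.

Han and Viaclovsky \cite[Theorem 1.5]{HV2} proved that a sequence of SFK metrics in $\cP$ subconverges smoothly under three hypotheses: $X$ is minimal, the classes converge to a point of the open cone $\KK$, and $\Vol B_s(x)\geq cs^4$ uniformly for $s<1$. They conjectured that the last hypothesis is redundant. Our main theorem proves this, and replaces the second hypothesis by boundedness.

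\begin{theorem}\label{main}
Let $(X,J,g_0)$ be a minimal ALE K\"ahler surface, and let $\omega_i\in\cP$ be SFK metrics whose classes $\kappa_i$ are bounded in $H^2(X,\RR)$.
\begin{enumerate}
\item[(a)] The constants $C_I(g_i)$ are bounded.
\item[(b)] Suppose that $\kappa_i\to\kappa_\infty$. Let $Z$ be the union of the compact curves on which $\kappa_\infty$ vanishes, and let $X_\infty$ be the orbifold obtained by contracting $Z$. Then a subsequence converges to a smooth ALE SFK orbifold metric on $X_\infty$. The convergence holds in the pointed Gromov--Hausdorff sense, and in every $C^{k,\alpha}_{\delta_0}(g_0)$ outside any neighborhood of $Z$.
\end{enumerate}
In particular, if $\kappa_\infty\in\KK$, a subsequence converges in every $C^{k,\alpha}_{\delta_0}(X,g_0)$ to an SFK metric in $\cP$ with class $\kappa_\infty$.
\end{theorem}

The proof does not use Cheeger--Gromov theory. In Section \ref{local} we work near the exceptional curves. We show that the singularities of a limit are removable, and descend through the necks by repeated linear rescaling. This bounds the local isoperimetric constant, by induction on the number of curves. In Section \ref{infinity} we estimate a metric in terms of the radius beyond which it is close to $g_0$. In Section \ref{radius} we bound this radius, using the convexity of the K-energy.

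\subsection{General results}
For resolutions, the classes need not be bounded.

\begin{corollary}\label{res}
Let $X$ be the minimal resolution of $\CC^2/\Gamma$, with its standard coordinates at infinity. Then $C_I(g)\leq C(\Gamma)$ for every SFK metric in $\cP$.
\end{corollary}

The continuity method of \cite[Corollary 1.7]{HV2} also becomes unconditional.

\begin{corollary}\label{exist}
If $X$ is minimal and $\cP$ contains an SFK metric, then so does every class in $\KK$.
\end{corollary}

In the open cone one may instead give up minimality, and assume a Sobolev bound.

\begin{theorem}\label{nonmin}
Let $X$ be any ALE K\"ahler surface, and let $\omega_i\in\cP$ be SFK with $C_S(g_i)$ bounded and $[\omega_i]\to\kappa_\infty\in\KK$. Then a subsequence converges in every $C^{k,\alpha}_{\delta_0}(X,g_0)$ to an SFK metric in $\cP$.
\end{theorem}

\subsection{Global results}
It is natural to ask whether Corollary \ref{res} holds for every minimal surface. It does not, so boundedness cannot be omitted from Theorem \ref{main}(a).

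\begin{theorem}\label{collapse}
For each $n\geq4$ there is a Stein ALE K\"ahler surface $X$, with group $\frac1n(1,1)$ and diffeomorphic to $\oo_{\PP^1}(-n)$, with the following property. Every $\kappa\in H^2(X,\RR)\cong\RR$ contains an SFK metric $g_\kappa\in\cP$, and $C_S(g_\kappa)\to\infty$ as the integral of $\kappa$ over the zero section tends to $-\infty$.
\end{theorem}

In \cite[Section 2.4]{HV2}, $C_S$ is bounded whenever a topological invariant $\mathcal C(X)$ is positive. For $\oo(-n)$ this invariant is $4-n$. So both that criterion and the range $n\geq4$ are sharp in this family.

\subsection{Related work}
The Sobolev bound of \cite{HV2} comes from the Yamabe invariant, as in the controlled cone of \cite{TV1,CLW}. Recent work on compact cscK surfaces \cite{ZZ,NC} also assumes non-collapsing or works in the controlled cone. Yao \cite{Y} has proved that ALE SFK metrics are unique in their class. We use his theorem only in Section \ref{examples}, but compactly supported geodesics, which appear in Section \ref{radius}, are also a tool in his proof.

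Lemmas \ref{cacc} and \ref{reg} are variants of estimates of Chen and Cheng \cite{CC}, arranged to work across a puncture. The quantity $e^{f/2}|df|^2$ and the idea of an auxiliary Monge--Amp\`ere equation are taken from their work. Singular barriers go back to Tsuji \cite{Ts}, and iterated affine rescaling to Caffarelli \cite{Ca}. The surfaces in Theorem \ref{collapse} are affine bundles, on which SFK metrics were first found by Honda \cite{Ho}. That theorem was suggested by \cite[Theorem 8.1]{HV2} and by the infinite families of antiflips in \cite{HTU}.

\section{Preliminaries}

\subsection{Notation}
We put $dd^c=\sqrt{-1}\partial\bar\partial$ and $\Delta_\omega=\tr_\omega dd^c$, and normalize $\oE=dd^c|z|^2$. Volumes are measured by $\omega^2$, and $\langle du,dv\rangle\omega^2=2du\wedge d^cv\wedge\omega$. Extend $r$ to a smooth function $r\geq1$ on $X$, constant near the compact curves, and let $X_s=\{r\leq s\}$. Fix a cutoff function $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\zeta_s=\zeta(r/s)$. A tensor is $O'(a)$ if its $k$th derivatives are bounded by $C_kar^{-k}$ for all $k$.

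Replacing $\omega_0$ by another element of $\cP$ does not change $\cP$ or the weighted spaces. We therefore assume that $g_0$ is scalar-flat.

\subsection{Facts about ALE K\"ahler surfaces}\label{facts}
Let $E=\bigcup E_j$ be the union of the compact curves in $X$. We use the following known results.

\smallskip
(F1) (\cite{HL}, \cite[Sections 2 and 3]{HRS}, \cite[Sections 2.3 and 3]{HV2}.) There is a proper holomorphic map $u:X\to\CC^N$ onto a normal affine surface $Y$, which contracts $E$ and embeds $X\setminus E$. The surface $Y$ is a deformation of $\CC^2/\Gamma$, so it has only quotient singularities \cite{EV}, and $H^1(X,\oo)=0$. If $X$ is minimal, it is the minimal resolution of $Y$.

The map $u$ extends to a morphism $\overline X\to\PP^N$, where $\overline X$ is a smooth projective surface with $h^{2,0}=0$ and $\overline X\setminus X$ is the preimage of the hyperplane at infinity. The components of $u$ may be taken asymptotic to homogeneous generators of $\CC[z_1,z_2]^\Gamma$. Hence $\beta=dd^c\log(1+|u|^2)$ is smooth, semipositive and big on $\overline X$, and for large $r$ we have $|u|\leq r^C$ and $\beta\geq r^{-C}\omega_0$.

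\smallskip
(F2) (\cite[Section 2.2]{HV2}.) Every $\omega\in\cP$ can be written as
\begin{equation}\label{decomp}
\omega=\omega_0+\theta+dd^c\varphi,\qquad \varphi\in C^\infty_{2-\mu}.
\end{equation}
Here $\theta$ is a harmonic $(1,1)$-form depending affinely on $\kappa=[\omega]$, and $\theta=O'((1+|\kappa|)r^{-3})$. Its trace is harmonic and decays, so it vanishes.

\smallskip
(F3) (\cite[Proposition 3.3]{DP}.) If a closed real $(1,1)$-form has positive integral over each component of a compact curve, then it becomes positive near that curve after adding $dd^c$ of a smooth function.

\smallskip
Since $\mu>1$, we have $dd^c(\log r^2+r^{-1})\geq cr^{-3}\omega_0$ for large $r$. Glue this function to $\epsilon|u|^2+C$ by a regularized maximum. This gives a smooth plurisubharmonic (psh) function $\rho\geq0$, strictly psh off $E$ and equal to $\log r^2+r^{-1}$ for large $r$. By Stokes' theorem, $\int_X(dd^c\rho)^2<\infty$.

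Let $Z\subset E$ be a union of curves. Its intersection form is negative definite, so there are $b_j>0$ such that $\sum_{E_j\subset Z} b_jE_j$ is negative on each curve of $Z$. Put $\psi_Z=\sum b_j\log|s_j|^2$, where $s_j$ defines $E_j$ and $|s_j|=1$ outside a compact set. Then $dd^c\psi_Z=\vartheta_Z+2\pi\sum b_j[E_j]$, where $\vartheta_Z$ is smooth, closed, compactly supported, and has positive integral over each curve of $Z$. By (F3) we may assume that $\vartheta_E>0$ near $E$. After scaling down the $b_j$, the function $\psi=\rho+\psi_E$ satisfies
\begin{equation}\label{omX}
dd^c\psi\geq\omega_X:=\vartheta_E+dd^c\rho\geq cr^{-3}\omega_0\quad\text{on }X.
\end{equation}

\subsection{An integral estimate}
Let $\omega$ be SFK and $\chi$ be K\"ahler on a complex surface, and put $h=\tr_\omega\chi$. Since $\Ric(\omega)$ is trace-free, $\langle\Ric(\omega),\chi\rangle\omega^2=-2\Ric(\omega)\wedge\chi$. The Chern--Lu inequality therefore reads
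\begin{equation}\label{CL}
(\Delta_\omega\log h)\,\omega^2\geq-2h^{-1}\Ric(\omega)\wedge\chi-Kh\,\omega^2,
\end{equation}
where the function $K$ is a universal multiple of $|Rm(\chi)|_\chi$.

\begin{lemma}\label{cacc}
Suppose that a smooth function $w$ and a constant $B\geq0$ satisfy
\begin{equation}\label{star}
dd^cw\geq\Ric(\omega)+(1+K)\chi-B\omega.
\end{equation}
Let $0<\epsilon\leq1\leq p$, $b=p^2/\epsilon$ and $\xi=\log h+bw$. Let $\Psi>0$ be locally Lipschitz with $\epsilon\leq\Psi'/\Psi\leq p$. Then, for every compactly supported smooth $\eta\geq 0$,
\[
\int\eta^2\Psi(\xi)(h-3bB)\,\omega^2\leq\frac4\epsilon\int\Psi(\xi)|d\eta|^2\omega^2.
\]
\end{lemma}

\begin{proof}
By \eqref{CL}, \eqref{star}, and the trace of \eqref{star},
\[
(\Delta_\omega\xi)\,\omega^2\geq-2h^{-1}dd^cw\wedge\chi+(h-3bB)\,\omega^2 .
\]
Multiply by $\eta^2\Psi$ and integrate. Define a symmetric form $q$ by $q(du,dv)\omega^2=2h^{-1}du\wedge d^cv\wedge\chi$, so that $0\leq q(dv,dv)\leq|dv|^2$. Since $d\log h=d\xi-b\,dw$, integration by parts turns the first term on the right into
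\[
\int\Psi\Big(q\big(2d\eta+\eta(\tfrac{\Psi'}{\Psi}-1)d\xi,\eta\, dw\big)+b\,q(\eta\, dw,\eta\, dw)\Big)\omega^2 .
\]
Completing the square, this is at least $-\frac1{2b}\int\Psi(4|d\eta|^2+p^2\eta^2|d\xi|^2)\omega^2$. The left side is at most
\[
\int\Psi\big(-\epsilon\eta^2|d\xi|^2+2\eta|d\eta||d\xi|\big)\omega^2\leq\int\Psi\Big(-\frac\epsilon2\eta^2|d\xi|^2+\frac2\epsilon|d\eta|^2\Big)\omega^2 .
\]
The terms containing $d\xi$ cancel.
\end{proof}

Suppose now that $\omega$ and $\chi$ are smooth, but $w$ is only defined off a compact curve, and is bounded above. A curve has zero capacity, so $\eta$ need not vanish near it. Taking $\epsilon=1$ and $\Psi=e^{p\xi}$, we obtain
\begin{equation}\label{Lp}
\int\eta^2h^{p+1}e^{p^3w}\omega^2\leq C(p,B,\sup w)\int\big(B\eta^2+h^p|d\eta|^2\big)\omega^2 .
\end{equation}

\subsection{Local regularity}

\begin{lemma}\label{reg}
Let $\omega$ be SFK on $B_1\setminus\{0\}\subset\CC^2$. Put $f=\log(\omega^2/\oE^2)$ and $h=\tr_\omega\oE$. If $\|f\|_{L^\infty}+\|h\|_{L^{100}}\leq\Lambda$, then $\omega$ extends smoothly to $B_1$. On $B_{1/2}$ we have $\omega\geq c(\Lambda)\oE$ and $\|\omega\|_{C^k}\leq C(k,\Lambda)$.
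\end{lemma}

\begin{proof}
We have $\Ric(\omega)=-dd^cf$ and $\Delta_\omega f=0$. The eigenvalues of $\omega$ lie between $h^{-1}$ and $Ch$. By H\"older's inequality and the Euclidean embedding $W^{1,12/7}\subset L^3$,
\begin{equation}\label{wsob}
\|\eta v\|_{L^3}^2\leq C\int|d(\eta v)|^2\omega^2,\qquad \int v^2|d\eta|^2\omega^2\leq C\|\eta\|_{C^1}^2\|v\|^2_{L^{5/2}({\rm supp}\,\eta)}
\end{equation}
for compactly supported $\eta$. Since $3>5/2$, these inequalities suffice for Moser iteration. Moreover $|d\zeta(|z|/s)|^2\to0$ in $L^{9/5}$ as $s\to0$. So in a Caccioppoli inequality whose right side is $\int G(\eta^2+|d\eta|^2)\omega^2$ with $G\in L^{9/4}_{loc}$, the function $\eta$ need not vanish near the origin. Applied to the bounded harmonic function $f$, this bounds $N=|df|^2$ in $L^1_{loc}(B_1)$.

We claim that $W=e^{f/6}N^{1/3}$ is subharmonic off the origin. It suffices to check this where $N>0$. Choose a unitary frame with $f_1=\sqrt N$ and $f_2=0$, and put $a={\rm Re}f_{11}$ and $b=f_{1\bar1}=-f_{2\bar2}$. Then $N_k=\sqrt N(f_{1k}+f_{k\bar1})$, and Bochner's formula gives $\Delta_\omega N=\sum|f_{jk}|^2+\sum|f_{j\bar k}|^2-bN$. The terms containing $f_{12}$, $f_{2\bar1}$, $f_{22}$ and ${\rm Im}f_{11}$ contribute nonnegatively to $\Delta_\omega W$. What remains is
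\[
\frac{3N\Delta_\omega W}{W}\geq a^2+2b^2-bN-\frac23(a+b)^2+\frac N3(a+b)+\frac{N^2}{12}=\frac13\Big(a-2b+\frac N2\Big)^2 .
\]

Now $W\in L^3_{loc}$, so $W^{4/3}\in L^{9/4}_{loc}$. We may therefore test $\Delta_\omega W\geq0$ against $\eta^2W^{1/3}\min(W,T)^{k-4/3}$, for $k\geq4/3$, and let $T\to\infty$. For $v=W^{k/2}$ this gives
\begin{equation}\label{moser}
\int|d(\eta v)|^2\omega^2\leq Ck^2\int v^2(\eta^2+|d\eta|^2)\,\omega^2,\qquad \eta\in C^\infty_c(B_1).
\end{equation}
Iteration with \eqref{wsob} bounds $W$, and hence $|df|$, on $B_{7/8}$.

Next test \eqref{CL}, with $\chi=\oE$, against $\eta^2\Psi$, where $\Psi=h\min(h,T)^{k-1}$ and $k\geq1$. Regard $\Psi$ as a function of $\xi=\log h$, so that $\Psi\leq\Psi'\leq k\Psi$. Integrating by parts as in Lemma \ref{cacc},
\[
\int\eta^2\Psi'|d\xi|^2\omega^2\leq\int\Big(2\eta\Psi|d\eta|\big(|d\xi|+|df|\big)+\eta^2\Psi'|d\xi||df|\Big)\omega^2 .
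\]
Since $|df|$ is bounded, \eqref{moser} follows for $v=h^{k/2}$ on $B_{7/8}$. Thus $h$ is bounded on $B_{3/4}$, and $\omega$ is uniformly equivalent to $\oE$ there.

By De Giorgi's theorem $f$ is H\"older continuous. A potential $\Phi$ of $\omega$ has bounded Laplacian and solves $(dd^c\Phi)^2=e^f\oE^2$ across the origin. By \cite{Wa}, such a solution satisfies an interior $C^{2,\alpha}$ estimate. Schauder theory for this equation and for $\Delta_\omega f=0$ gives the rest.
\end{proof}

\section{Compactness I. Estimates near the exceptional curves}\label{local}

In this section $E=\bigcup E_j$ is the exceptional set of the minimal resolution of $\CC^2/\Gamma$, the set $U_s$ is the preimage of $\{|z|<s\}$, and $\chi$ is a fixed K\"ahler form on the resolution. The discrepancies $-a_j$ of the minimal resolution of a quotient singularity satisfy $0\leq a_j<1$. Thus
\begin{equation}\label{discrep}
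\oE^2=\prod|s_j|^{-2a_j}\times(\text{a smooth volume form}).
\end{equation}
Every connected union of the $E_j$ again contracts to a log terminal, hence quotient, singularity \cite[Chapter 4]{KM}. The singularity is rational, so line bundles of nonnegative degree on each $E_j$ are globally generated \cite[Theorem 12.1]{Li}. We may therefore fix closed semipositive forms $\chi_j$ with $\int_{E_l}\chi_j=\delta_{jl}$. For a class $\kappa$, put $\chi_\kappa=\sum(\kappa\cdot E_j)\chi_j$.

\begin{definition}
Let $\FF(\Gamma,\Lambda)$ be the set of SFK metrics $\omega$ on $U_2$ such that every $E_j$ has area at most $\Lambda$, and $\Lambda^{-1}\oE\leq\omega\leq\Lambda\oE$ on the collar $\{1<|z|<2\}$.
\end{definition}

\subsection{Convergence away from the null curves}
Let $\omega\in\FF(\Gamma,\Lambda)$ have class $\kappa$, and put $f=\log(\omega^2/\oE^2)$. By \eqref{discrep},
\begin{equation}\label{flux}
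dd^cf\wedge\omega=2\pi\sum a_j[E_j]\wedge\omega\geq0 .
\end{equation}
Hence $f\leq C$ on $U_2$, and so $\Delta_\omega|z|^2\geq2e^{-f/2}\geq c$ off $E$. Using $|z|^2$ as a barrier, we get the following maximum principle for functions $v$ that are smooth off $E$ and bounded above:
\begin{equation}\label{MP}
\Delta_\omega v\geq-1\text{ on }U_{3/2}\setminus E\quad\Longrightarrow\quad v\leq\max_{\partial U_{3/2}}v+C\text{ on }U_{3/2}\setminus E.
\end{equation}

\begin{lemma}\label{pot}
On $U_{3/2}$ we have $\omega=\chi_\kappa+dd^c\varphi$, with $\varphi$ smooth and $|\varphi|\leq C(\Gamma,\Lambda)$.
\end{lemma}

\begin{proof}
The form $\omega$ lifts to a closed positive current on $B_2\subset\CC^2$, whose mass on $B_{7/4}$ is bounded by Stokes' theorem. So it has a $\Gamma$-invariant psh potential $\Phi$ on $B_{5/3}$ with bounded $L^1$ norm. By elliptic estimates, $\Phi$ is uniformly bounded on $\{|z|=3/2\}$. Fix such potentials $\Phi_j$ for the $\chi_j$, and let $\varphi=\Phi-\sum(\kappa\cdot E_j)\Phi_j$.

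Since $H^1(U_2,\oo)=0$, the exact form $\omega-\chi_\kappa$ has some smooth potential. It differs from $\varphi$ by a pluriharmonic function on the punctured ball, and this extends. So $\varphi$ is smooth. The upper bound follows from $\Delta_\chi\varphi\geq-C$. The lower bound follows from $\Delta_\omega\varphi\leq2$ and \eqref{MP}.
\end{proof}

\begin{lemma}\label{conv}
Let $\omega_i\in\FF(\Gamma,\Lambda)$ have classes $\kappa_i\to\kappa$, and let $Z$ be the union of the $E_j$ with $\kappa\cdot E_j=0$. Then a subsequence converges in $C^\infty_{loc}(U_2\setminus Z)$ to an SFK metric $\omega_\infty$.
\end{lemma}

\begin{proof}
For small $\epsilon>0$, the form $\chi_\kappa+\epsilon\vartheta_Z$ has positive integral over every $E_j$. Apply (F3), cut off, and add a large multiple of a smooth psh function that is strictly psh off $E$. We obtain $\psi'\leq0$ on $U_2$, with $\psi'-\epsilon\psi_Z$ smooth, such that $\chi_{\kappa_i}+dd^c\psi'\geq c\chi$ for large $i$.

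Let $\varphi_i$ be given by Lemma \ref{pot}. Put $F=\log(\omega_i^2/\chi^2)$ and $\sigma=B(\psi'-\varphi_i)$. Then
\[
dd^c\sigma\geq Bc\chi-B\omega_i,\qquad dd^cF=\Ric(\chi)-\Ric(\omega_i).
\]
For a large fixed $B$, it follows that $\Delta_{\omega_i}(\sigma\pm F)\geq-2B$ and that $w=\sigma-F$ satisfies \eqref{star} off $Z$. By \eqref{MP}, $\sigma\pm F\leq C$. So $|F|\leq C-B\psi'$ and $2B\psi'-C\leq w\leq C$. The volume of $U_2$ is bounded, since $f\leq C$. Now \eqref{Lp} gives, for every $p\geq 1$,
\begin{equation}\label{weighted}
\int_{U_{5/4}}(\tr_{\omega_i}\chi)^{p+1}e^{2Bp^3\psi'}\omega_i^2\leq C(p).
\end{equation}
Lemma \ref{reg} applies in charts disjoint from $Z$.
\end{proof}

\subsection{Removal of singularities}

\begin{lemma}\label{remove}
If $Z=E$ in Lemma \ref{conv}, then $\omega_\infty$ lifts to a smooth K\"ahler metric on $B_2\subset\CC^2$.
\end{lemma}

\begin{proof}
Choose $C_0$ with $f_i>-C_0$ on the collar, and let $v_i=\min\{(-f_i-C_0)_+,1\}$. By \eqref{flux},
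\[
\int|dv_i|^2\omega_i^2\leq4\pi\sum a_j\,\kappa_i\cdot E_j\to0 .
\]
The limit of the $v_i$ is thus constant on the punctured ball, and it vanishes on the collar. Hence $f=\lim f_i$ satisfies $-C_0\leq f\leq C$.

Since $\chi_{\kappa_i}\to0$, Lemma \ref{pot} shows that $\omega_\infty=dd^c\Phi$ on $B_{3/2}\setminus\{0\}$, with $\Phi$ bounded and psh. The Monge--Amp\`ere measure of a bounded psh function has no atoms, so $(dd^c\Phi)^2=e^f\oE^2$ across the origin. On a ball, the solution of the Dirichlet problem with bounded density and smooth boundary data is H\"older continuous \cite{GKZ}. Let $\alpha>0$ be the exponent, and put $h=\tr_{\omega_\infty}\oE$. Then, for small $s$,
\[
\int_{B_{2s}}h\,\omega_\infty^2=2\int_{B_{2s}}dd^c\Phi\wedge\oE\leq Cs^{2+\alpha},\qquad\int_{B_{2s}\setminus B_s}h^2\omega_\infty^2\leq Cs^{-C}.
\]
The second bound is \eqref{weighted} with $p=1$. Indeed $\psi'\geq C\log|z|-C$ and $\oE\leq C|z|^{-C}\chi$ near $E$, as one sees by embedding $\CC^2/\Gamma$ with homogeneous invariants. By H\"older's inequality, for some small $\epsilon>0$,
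\begin{equation}\label{cut}
s^{-2}\int_{B_{2s}\setminus B_s}h^{1+\epsilon}\omega_\infty^2\to0\quad\text{as }s\to0 .
\end{equation}

Apply Lemma \ref{cacc} with $\chi=\oE$, $B=0$, the bounded function $w=|z|^2-f$, and $\Psi=\min(e^{p\xi},Te^{\epsilon\xi})$. By \eqref{cut}, for each $T$ we may take $\eta=1$ near the origin. Letting $T\to\infty$ shows that $h\in L^{p+1}(B_1)$ for every $p$. Lemma \ref{reg} completes the proof.
\end{proof}

\subsection{The necks}
A linear automorphism of $\CC^2$ that commutes with $\Gamma$ lifts to the minimal resolution.

\begin{lemma}\label{step}
Given $\Gamma$ and $\Lambda$, there is $\delta>0$ with the following property. Let $\omega\in\FF(\Gamma,\Lambda)$, and suppose that every $E_j$ has area at most $\delta$. Then there are $\lambda\in[\delta,\frac12]$ and a linear map $A$ commuting with $\Gamma$, with $\delta|z|\leq|Az|\leq\frac12|z|$, such that $\frac12\oE\leq\lambda^{-2}A^*\omega\leq2\oE$ on the collar.
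\end{lemma}

\begin{proof}
Otherwise take counterexamples $\omega_i$ with $\delta_i\to0$. By Lemmas \ref{conv} and \ref{remove}, a subsequence converges off the origin to a smooth $\Gamma$-invariant metric $\omega_\infty$. Let $Q$ be the positive Hermitian matrix with $Q^*(\omega_\infty(0))=\oE$. It commutes with $\Gamma$. Fix $\lambda\leq\frac12$ so small that $A=\lambda Q$ has norm at most $\frac12$ and $\frac23\oE\leq\lambda^{-2}A^*\omega_\infty\leq\frac32\oE$ on $B_2$. This pair works for all large $i$, a contradiction.
\end{proof}

For a domain $D$ with a metric, let $P(D)$ be the least constant such that $\inf_{c\in\RR}\|v-c\|_{L^{4/3}(D)}\leq P(D)\|dv\|_{L^1(D)}$ for all $v$. It is scale invariant.

\begin{proposition}\label{localiso}
For $\omega\in\FF(\Gamma,\Lambda)$ we have $P(U_2,\omega)\leq C(\Gamma,\Lambda)$.
\end{proposition}

\begin{proof}
We use induction on the number of curves in $E$.

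First we prove a bound $C(\Gamma,\Lambda,\delta)$ when some $E_j$ has area at least $\delta>0$. It suffices to consider a convergent sequence as in Lemma \ref{conv}, and here $Z\neq E$. The components of $Z$, if there are any, have disjoint neighborhoods of the form $U_2'$, belonging to groups $\Gamma'$ with fewer curves. By Lemma \ref{conv}, the restrictions of the $\omega_i$ lie in some $\FF(\Gamma',\Lambda')$. So $P(U_2')$ is bounded by induction. On the connected domain $U_2\setminus\bigcup\overline{U'_{3/2}}$ the metrics are uniformly equivalent to $\chi$. These finitely many domains have bounded volume, and their overlaps have volume bounded below. Hence $P(U_2)$ is bounded.

In general, assume $\Lambda\geq2$ and take $\delta$ from Lemma \ref{step}. As long as all areas are at most $\delta$, replace $\omega$ by $\lambda^{-2}A^*\omega$. Each step multiplies the areas by at least $4$. So the process stops, after $m$ steps say, at a metric in $\FF(\Gamma,\max(\Lambda,\delta^{-1}))$ to which the first case applies.

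Let $(\lambda_k,A_k)$ be the successive choices. Put $s_k=\lambda_1\cdots\lambda_k$ and $G_k=A_1\cdots A_k$, and define
\[
N_k=G_k\big(U_2\setminus A_{k+1}\overline{U_1}\big)\quad(0\leq k<m),\qquad N_m=G_m(U_2).
\]
These sets cover $U_2$ with multiplicity at most two. For $k<m$, Lemma \ref{conv} shows that $s_k^{-2}G_k^*\omega$ is uniformly equivalent to $\oE$ on $U_2\setminus A_{k+1}\overline{U_1}$. The $A_k$ range over a compact set. Therefore
\[
P(N_k)\leq C,\qquad \Vol(N_k)\leq Cs_k^4,\qquad\Vol(N_k\cap N_{k+1})\geq cs_k^4 .
\]
Given $v$, let $e_k=\|dv\|_{L^1(N_k)}$, and choose $c_k$ with $\|v-c_k\|_{L^{4/3}(N_k)}\leq Ce_k$. Then $|c_k-c_{k+1}|\leq Cs_k^{-3}(e_k+e_{k+1})$. Since $s_{k+1}\leq s_k/2$,
\[
\|v-c_0\|_{L^{4/3}(U_2)}\leq C\sum_k\Big(e_k+\sum_{j<k}\frac{s_k^3}{s_j^3}(e_j+e_{j+1})\Big)\leq C\|dv\|_{L^1(U_2)},
\]
with $C$ independent of $m$.
\end{proof}

\section{Compactness II. Estimates at infinity}\label{infinity}

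In this section $X$ need not be minimal. Fix $1<\nu'<\nu<\min(\mu,\frac32)$, put $\gamma=2\nu'-2\in(0,1)$, and fix a large radius $R_0$. Let $\omega\in\cP$ be SFK with class $\kappa$, and put $F=\log(\omega^2/\omega_0^2)$. Unless stated otherwise, norms of tensors refer to $g_0$.

\begin{definition}
A number $R\geq R_0$ is \emph{admissible} if $|\omega-\omega_0|\leq\frac12(R/r)^\nu$ on $\{r\geq R\}$. The \emph{Euclidean radius} $R(\omega)$ is the least admissible number.
\end{definition}

Since $\nu<\mu$, this radius is finite. For the same reason, if $R=R(\omega)>R_0$, then equality holds at some point of $\{r\geq R\}$.

We use the barrier $\sigma_R=A(\psi-\log R^2)+2r^2/R^2$. By \eqref{omX}, we can fix $A$, independent of $R$, so that
\begin{equation}\label{barrier}
dd^c\sigma_R\geq R^{-2}\omega_0+C_0r^{-3}\omega_0,
\end{equation}
where $C_0r^{-3}$ dominates a large multiple of $|Rm(g_0)|$.

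\begin{lemma}\label{annulus}
Let $R$ be admissible. Then $|F|\leq C-\sigma_R$ on $X_{4R}$, and $\int_{X_{3R}}\omega\wedge\omega_0\leq CR^4$. For each $\delta>0$ we have $\omega\geq c\,\omega_0$ and $\omega=O'(1)$ on $\{r\geq\max(\delta R,R_0)\}$, with constants depending on $\delta$. If $R$ is bounded, such estimates hold on every compact subset of $X\setminus E$.
\end{lemma}

\begin{proof}
Since $dd^cF=\Ric(\omega_0)-\Ric(\omega)$, the functions $\sigma_R\pm F$ are $\omega$-subharmonic. They are bounded on $\partial X_{4R}$, which gives the first claim. The second follows from \eqref{barrier} and $\int dd^c(\zeta_{3R}\sigma_R)\wedge\omega=0$.

The function $w=\sigma_R-F$ satisfies $2\sigma_R-C\leq w\leq C$ on $X_{4R}$. It satisfies \eqref{star} with $B=0$ for the metrics $R^{-2}\omega$ and $\chi=R^{-2}\omega_0$. Apply \eqref{Lp} with $\eta=\zeta_{2R}$, and then Lemma \ref{reg} in charts on which $\sigma_R$ is bounded below. Where $r\geq \frac32R$, Lemma \ref{reg} applies directly, in holomorphic charts of size comparable to $r$.
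\end{proof}

\begin{lemma}\label{decay}
Let $R$ be admissible with $1+|\kappa|\leq\Lambda R^2$. After adding a constant to $\varphi$ in \eqref{decomp}, we have on $\{r\geq5R\}$
\[
\varphi=m\log(r/R)+O'\big(R^2(R/r)^\gamma\big),\quad |m|\leq C(1+|\kappa|),\quad\omega-\omega_0=O'\big((R/r)^2\big).
\]
The constants depend only on $\Lambda$ and the fixed data. In particular, if $R=R(\omega)>R_0$, then
\begin{equation}\label{nontriv}
\sup_{R\leq r\leq CR}|\omega-\omega_0|\geq c .
\end{equation}
\end{lemma}

\begin{proof}
We use the standard weighted theory of the Laplacian \cite{Ba}. By Lemma \ref{annulus} and interpolation, $\omega-\omega_0=O'((R/r)^{\nu'})$ for $r\geq2R$. We have $\Delta_\omega F=\tr_\omega\Ric(\omega_0)$, and $g_0$ is scalar-flat. Hence $\Delta_{Euc}F=O'(r^{-2}(R/r)^{2+\gamma})$, and so
\[
F=m'r^{-2}+O'\big((R/r)^{2+\gamma}\big)\quad\text{for }r\geq 3R.
\]
By the divergence theorem, $m'$ is a fixed multiple of $\int_X\Ric(\omega_0)\wedge\omega$. This equals $\int_X\Ric(\omega_0)\wedge\theta$, since the boundary term coming from $\varphi$ is $O(r^{2-2\mu})$. Thus $|m'|\leq C(1+|\kappa|)$.

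Write $\Delta_{\omega_0}\varphi=\tr_{\omega_0}\omega-2=f_1+f_2$, with $f_1$ supported in $X_{3R}$ and $f_2$ in $\{r\geq2R\}$. By Lemma \ref{annulus}, $\|f_1\|_{L^1}\leq CR^4$, so the Green potential of $f_1$ is $O'(R^4r^{-2})$ for $r\geq4R$. Also $f_2=O'(R^{\nu'}r^{-\nu'})$ is the Laplacian of a function that is $O'(R^{\nu'}r^{2-\nu'})$. Harmonic functions of sublinear growth are constant. So, up to a constant, $\varphi=O'(r^2(R/r)^{\nu'})$ for $r\geq4R$.

Finally $F-\Delta_{\omega_0}\varphi$ is quadratic in $\omega-\omega_0$, so $\Delta_{Euc}\varphi=m'r^{-2}+O'((R/r)^{2+\gamma})$. The expansion of $\varphi$ follows, and with it the bound on $\omega-\omega_0$. Since $\nu<2$, a point of equality in the definition of $R(\omega)$ must lie in $X_{CR}$. This gives \eqref{nontriv}.
\end{proof}

\section{Compactness III. The Euclidean radius is bounded}\label{radius}

\begin{proposition}\label{Rbound}
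If $X$ is minimal, then $R(\omega)$ is bounded on any set of SFK metrics in $\cP$ with bounded classes.
\end{proposition}

Suppose instead that $R=R(\omega)\to\infty$ along a sequence, whose index we suppress. Let $0<\epsilon<\frac14$ be a small number, to be fixed below. All estimates are for $R$ large depending on $\epsilon$, and the constants $c,C$ are independent of $\epsilon$.

\subsection{A comparison metric}
We first find $\varphi_b$, supported in a fixed compact set and bounded in $C^\infty$, such that $\omega_b=\omega_0+\theta+dd^c\varphi_b\geq0$. Near $E$, the form $\chi_\kappa-\omega_0-\theta$ has a smooth potential depending affinely on $\kappa$, and $\chi_\kappa\geq0$. Cut off this potential and add $A'\zeta_s\rho$, choosing first $A'$ and then $s$ large. The result is $\varphi_b$.

Normalize $\varphi$ as in Lemma \ref{decay}, and put
\[
L=R^{1+\epsilon},\qquad v_1=(1-\tau)\zeta_L(\varphi-\varphi_b),\qquad\omega'=\omega-dd^cv_1,\qquad S=\sup|v_1| .
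\]
Here $0<\tau<\frac12$ depends on $\omega$, and is so small that $\tau\,dd^c(\zeta_L(\varphi-\varphi_b))$ has norm at most $1$ in $C^2_{-3}$. On $X_L$ we have $\omega'=(1-\tau)\omega_b+\tau\omega>0$. By Lemma \ref{decay},
\[
|\omega'-\omega_0|\leq Cr^{-3}+CR^{2-\gamma\epsilon}r^{-2}\mathbf 1_{\{r\geq L\}},
\]
with the corresponding bounds on two derivatives. So $\omega'$ is K\"ahler, $\omega'\leq C\omega_0$, and $\omega'\geq\frac12\omega_0$ outside a fixed set $X_{r_1}$.

Let $\Omega=\zeta_{r_1}\omega_0^2+(1-\zeta_{r_1})\omega'^2$. This volume form is uniformly equivalent to $\omega_0^2$, and its Ricci form $\varrho$ satisfies
\begin{equation}\label{ricci}
|\varrho|\leq Cr^{-3}+CR^{2-\gamma\epsilon}r^{-4}\mathbf 1_{\{r\geq L\}} .
\end{equation}

\begin{lemma}\label{size}
We have $cR^2\leq S\leq R^C$. Let $dV$ be a smooth volume form on $\overline X$. For some fixed $q>1$, the densities $\omega^2/dV$ and $\omega'^2/dV$ have norm at most $S^C$ in $L^q(X_S,dV)$.
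\end{lemma}

\begin{proof}
If $S/R^2\to0$ along a subsequence, then $\varphi/R^2\to0$ uniformly on $X_L$. By Lemma \ref{annulus} and interpolation, $\omega-\omega_0\to0$ on $\{R\leq r\leq CR\}$. This contradicts \eqref{nontriv}.

Near each component of $E$ we have the function $|z|^2$ of Section \ref{local}. Cut these functions off, and add $r^2$ and a large multiple of $\rho$. We get a continuous psh function $\rho_1$ such that $dd^c\rho_1$ is comparable to the local form $\oE$ near $E$, and to $\omega_0$ elsewhere. By Lemma \ref{annulus}, $F\leq C\log R$ outside a fixed neighborhood of $E$. Inside it, $\log(\omega^2/\oE^2)$ is subharmonic by \eqref{flux}. Together with \eqref{discrep} and $\omega'\leq C\omega_0$, this gives
\[
\omega^2+\omega'^2\leq R^C(dd^c\rho_1)^2\quad\text{on }X\setminus E.
\]
The $L^q$ bound follows from $a_j<1$ and (F1). It also follows that $\Delta_\omega\rho_1$ and $\Delta_{\omega'}\rho_1$ are at least $R^{-C}$. Since $\Delta_\omega v_1\leq2$ and $\Delta_{\omega'}v_1\geq-2$, the maximum principle on $X_{2L}$ gives $S\leq R^C$.
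\end{proof}

From now on let
\[
r_0=S^{1/2+\epsilon},\qquad T=S^{1-\gamma\epsilon/4}.
\]
Note that $L/r_0\to0$ and $S/r_0^2\to0$.

\subsection{The geodesic}
The restriction of $\omega'$ to $X_{3r_0}$ extends to a K\"ahler form $\overline\omega$ on $\overline X$, on which we need no bounds. To see this, note that $H^2(\overline X,\RR)\to H^2(X,\RR)$ is onto, because $S^3/\Gamma$ is a rational homology sphere. By (F1), $\omega'=\overline\theta+dd^cg$ on $X$, with $\overline\theta$ a smooth closed $(1,1)$-form on $\overline X$. The curve $\overline X\setminus X$ is the support of an effective $\mathbb Q$-divisor that is positive on each of its components: subtract a suitable small combination of contracted curves from the pullback of the hyperplane. By (F3), $X$ has an exhaustion function $\hat\rho$ such that $dd^c\hat\rho$ extends to a K\"ahler form near $\overline X\setminus X$. Now take $\overline\omega=\overline\theta+dd^c(\zeta_sg)+A'dd^c\widetilde\max(\hat\rho,a)$, with a regularized maximum and with $a,s,A'$ successively large.

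Write $\omega_v=\overline\omega+dd^cv$. Let $v_t$, $0\leq t\leq1$, be the weak geodesic from $0$ to $v_1$ on $(\overline X,\overline\omega)$, that is, the upper envelope of the subgeodesics with at most these boundary values. We use three known facts.
\begin{enumerate}
\item[(G1)] The function $v_t(x)$ is $C^{1,1}$ on $\overline X\times[0,1]$ and convex in $t$ \cite{CTW}.
\item[(G2)] The distribution of $\dot v_t$ with respect to $\omega_{v_t}^2$ is independent of $t$ \cite{Be}.
\item[(G3)] The K-energy is continuous and convex along $v_t$. At either endpoint, its derivative in the direction of the geodesic is at least the value given by the first variation formula \cite[Theorem 1.1 and Lemma 3.5]{BB}.
\end{enumerate}

Both $-tS$ and $-S\zeta_{r_0}$ belong to the family defining the envelope, and $v_t\leq tv_1$. Hence $|v_t|\leq tS$, and $v_t=0$ outside $X_{2r_0}$. By the Chen--Tian formula, the K-energy along the geodesic is
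\[
M(v_t)=\int_{X_{3r_0}}\log\frac{\omega_{v_t}^2}{\Omega}\,\omega_{v_t}^2-\int v_t\,\varrho\wedge(\omega'+\omega_{v_t}),
\]
up to a constant and a multiple of the Monge--Amp\`ere energy, which is affine in $t$. The first variation of $M$ at $v_1$ is $-2\int\dot v_1\Ric(\omega)\wedge\omega=0$. By (G3), $M(v_t)$ is therefore nonincreasing, so
\begin{equation}\label{Mbound}
M(v_t)\leq M(0)\leq C .
\end{equation}
We apply this at the early time $t=T/S$. Write $v=v_{T/S}$, so that $|v|\leq T$, and $\omega_v^2=G\,\Omega$.

\begin{lemma}\label{entropy}
$\displaystyle\int_{X_{3r_0}}(G\log G-G+1)\,\Omega\leq CT^2/\log S$.
\end{lemma}

\begin{proof}
The integral $\int(G-1)\Omega=\int(\omega'^2-\Omega)$ is bounded. So by \eqref{Mbound} it suffices to prove
\begin{equation}\label{ricmass}
\int_{X_{2r_0}}|\varrho|\,\omega_0\wedge\omega_v\leq CT/\log S,
\end{equation}
and the same bound with $v$ replaced by $0$. The proof below covers both.

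Let $a=\log T$. Since $(a-\rho)_+=\max(\rho,a)-\rho$, integration by parts gives
\[
\int(a-\rho)_+dd^c\rho\wedge\omega_v\leq\int(a-\rho)_+dd^c\rho\wedge\omega'+2T\int_X(dd^c\rho)^2\leq CT .
\]
On $X_{T^{1/4}}$ we have $a-\rho\geq a/3$. The integral $\int\vartheta_E\wedge\omega_v$ depends only on $\kappa$. So by \eqref{omX},
\[
\int_{X_{T^{1/4}}}r^{-3}\omega_0\wedge\omega_v\leq CT/\log T\leq CT/\log S .
\]
Integrating against $\zeta_s$ gives $\int_{X_s}\omega_0\wedge\omega_v\leq C(s^4+Ts^2)$. Summing over dyadic annuli, the remaining contributions of \eqref{ricci} to \eqref{ricmass} are at most
\[
C\big(r_0+T^{3/4}+R^{2-\gamma\epsilon}\log S+TR^{-2\epsilon}\big).
\]
This is $o(T/\log S)$, by Lemma \ref{size}.
\end{proof}

The next lemma uses a level set argument in the style of Talenti \cite{Ta}.

\begin{lemma}\label{velocity}
If $\epsilon$ is small enough, then
\[
\int_{\{\dot v_0>S/4\}}\omega'^2+\int_{\{\dot v_1<-S/4\}}\omega^2\leq CT^2 .
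\]
\end{lemma}

\begin{proof}
Put $H=T^2/\log S$. On $X_{3r_0}$ write $\omega_v^2-\omega'^2=(f_1+f_2)\Omega$, where $f_1=(G-1)\mathbf 1_{\{G\leq2\}}$. By Lemma \ref{entropy}, $\|f_1\|^2_{L^2(\Omega)}+\|f_2\|_{L^1(\Omega)}\leq CH$.

Let $V_j=4^{-j}\Omega(X_{3r_0})$, and let $l$ be the last index with $V_l\geq T^2$. By the choice of $r_0$ and $T$, we have $l\leq C\epsilon\log S$. Let $s_j$ be the least $s\geq0$ with $\Omega(\{|v|>s\})\leq V_j$, so $s_0=0$. For $j<l$ put
\[
w={\rm sign}(v)\min\{(|v|-s_j)_+,\,s_{j+1}-s_j\}.
\]
Then
\[
\int dw\wedge d^cw\wedge(\omega'+\omega_v)=\int w\,(\omega'^2-\omega_v^2)\leq(s_{j+1}-s_j)\int_{\{|v|>s_j\}}|f_1+f_2|\,\Omega .
\]
If $s_{j+1}>s_j$, the set $\{|v|\geq s_{j+1}\}\setminus X_{r_1}$ has measure at least $V_{j+1}/2$. By the Sobolev inequality of $g_0$ on $\{r\geq r_1\}$, the left side is thus at least $c(s_{j+1}-s_j)^2V_j^{1/2}$.

Let $a(V)$ be the mean over $[0,V]$ of the decreasing rearrangement of $|f_1|$. We have shown that
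\[
s_{j+1}-s_j\leq CV_j^{1/2}a(V_j)+CHV_j^{-1/2}.
\]
By Hardy's inequality, $\sum_jV_ja(V_j)^2\leq C\int_0^\infty a^2\leq CH$. So, by Cauchy--Schwarz,
\[
s_l\leq C\sqrt{lH}+CH/T\leq C\big(\sqrt\epsilon+1/\log S\big)T .
\]
Fix $\epsilon$ so small that this is at most $T/4$ for large $S$. Then $\{|v|>T/4\}$ has $\Omega$-measure at most $4T^2$. By the bounds on $f_1$ and $f_2$, its measure for both $\omega'^2$ and $\omega_v^2$ is at most $CT^2$.

At $t=T/S$, convexity gives $\dot v_0\leq v/t\leq\dot v_t$. So $\{\dot v_0>S/4\}$ and $\{\dot v_t<-S/4\}$ both lie in $\{|v|>T/4\}$. Now apply (G2).
\end{proof}

\subsection{Proof of Proposition \ref{Rbound}}
Suppose first that $\min v_1=-S$. Choose a continuous function $0\leq k\leq1$, equal to $1$ on $\{\dot v_1\leq-S/3\}$ and vanishing outside $\{\dot v_1<-S/4\}$. By Lemmas \ref{velocity} and \ref{size}, the density $T^{-2}k\,\omega^2/dV$ has $L^1$ norm at most $C$ and $L^q$ norm at most $S^C$. By interpolation, its $L^p$ norm is at most $CS^{\gamma\epsilon/4}$, for some $p>1$ depending on $\epsilon$.

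By \cite[Theorem 4.1]{BEGZ}, if $g\geq0$ lies in $L^p(dV)$ and $\int g\,dV=\int\beta^2$, then $(\beta+dd^c\eta_0)^2=g\,dV$ has a bounded $\beta$-psh solution with oscillation at most $C(p)\|g\|_{L^p}^{1/2}$. Apply this with $g\,dV=cT^{-2}k\,\omega^2+c'dV$, where $c'\geq0$ adjusts the total mass. Let $\eta=CT(\eta_0+\log(1+|u|^2))$, normalized by a constant so that its maximum on $X_{3r_0}$ is $0$. Then $\eta$ is psh, and on $X_{3r_0}$
\[
(dd^c\eta)^2\geq2k\,\omega^2,\qquad|\eta|\leq C(p)\,T\big(S^{\gamma\epsilon/8}+\log S\big)=o(S).
\]

The lower semicontinuous function $v_1-\eta$ attains its minimum $-S'$ on $X_{3r_0}$ at some point $x$. We have $S'\geq S-o(S)$, and $x\in X_{2L}$ because $v_1(x)<0$. The function $\max(v_t,\eta-tS')$ equals $v_t$ outside $X_{2r_0}$ and at $t=0,1$. It therefore extends to a subgeodesic on $\overline X$, and so $v_t\geq\eta-tS'$. Equality holds at $(x,1)$. Hence $\dot v_1(x)\leq-S'$, and $k(x)=1$.

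The smooth function $v_1+S'$ touches $\eta$ from above at $x$. A bounded pluripotential subsolution with continuous density is a viscosity subsolution \cite[Section 1]{EGZ}. Thus $dd^cv_1\geq0$ and $(dd^cv_1)^2\geq2\omega^2$ at $x$. This is impossible, since $dd^cv_1=\omega-\omega'<\omega$.

If instead $\max v_1=S$, apply the same argument to the reversed geodesic $v_{1-t}-v_1$, with $\omega$ and $\omega'$ interchanged. \qed

\subsection{Completion of proof of Theorem \ref{main}}
By Proposition \ref{Rbound}, one number $R$ is admissible for all $i$. By Lemmas \ref{annulus} and \ref{decay}, outside any neighborhood of $E$ the $\omega_i$ are uniformly equivalent to $\omega_0$, and $\omega_i-\omega_0=O'(r^{-2})$ uniformly. The components of $E$ have disjoint neighborhoods of the form $U_2$, on which the $\omega_i$ lie in fixed families $\FF(\Gamma',\Lambda)$.

On $X\setminus\bigcup U_{3/2}$, the inequality $\|v\|_{L^{4/3}}\leq C\|dv\|_{L^1}$ holds for $g_0$ and all $v$ of bounded support. So it holds uniformly for the $g_i$. Combining it with Proposition \ref{localiso} along the overlaps proves (a).

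By Lemma \ref{conv}, a subsequence converges in $C^\infty_{loc}(X\setminus Z)$ to an SFK metric. Since $\delta_0>-2$, the convergence holds in $C^{k,\alpha}_{\delta_0}$ outside any neighborhood of $Z$. Lemma \ref{remove}, applied near each component of $Z$, shows that the limit is a smooth orbifold metric on $X_\infty$.

Finally, the neighborhood $U_s$ of a component of $Z$ has $g_i$-volume at most $Cs^4$, since $f\leq C$. By (a), each of its points is within distance $Cs$ of $\partial U_s$. For large $i$, $\partial U_s$ has diameter at most $Cs$. Gromov--Hausdorff convergence follows. \qed

\section{Existence results and non-minimal surfaces}

\subsection{Proof of Corollaries \ref{res} and \ref{exist}}
On the minimal resolution of $\CC^2/\Gamma$, the dilation $D_\lambda$ by $\lambda>0$ is an automorphism. The map $\omega\mapsto\lambda^{-2}D_\lambda^*\omega$ preserves $\cP$, scalar-flatness and $C_I$, and multiplies the class by $\lambda^{-2}$. So we may assume $|\kappa|\leq1$, and Corollary \ref{res} follows from Theorem \ref{main}(a).

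The set of classes in $\KK$ that contain an SFK metric is open by \cite[Section 8]{HV1}. It is closed by Theorem \ref{main}. Since $\KK$ is convex, Corollary \ref{exist} follows. \qed

\subsection{The Euclidean radius under a Sobolev bound}
If $C_S(g)$ is bounded, Moser iteration gives a substitute for \eqref{MP} on any bounded domain $D$:
\begin{equation}\label{MP2}
\Delta_\omega v\geq-1\quad\Longrightarrow\quad v\leq\max_{\partial D}v+C\Vol(D)^{1/2}.
\end{equation}

\begin{proposition}\label{sobR}
Let $X$ be any ALE K\"ahler surface. If $\omega\in\cP$ is SFK with class $\kappa$ and $C_S(g)\leq\Lambda$, then $R(\omega)^2\leq C(\Lambda)(1+|\kappa|)$.
\end{proposition}

\begin{proof}
Suppose that $(1+|\kappa|)/R^2\to0$ along a sequence, where $R=R(\omega)$. Normalize $\varphi$ as in Lemma \ref{decay}. By Stokes' theorem,
\[
\int_{X_{10R}}\omega^2=\int_{X_{10R}}\big(\omega-dd^c(\zeta_{5R}\varphi)\big)^2\leq CR^4 .
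\]
By \eqref{barrier}, there are $\epsilon\to0$ with $\theta+\epsilon R^2dd^c\sigma_R\geq0$. Then $\Delta_\omega(\epsilon R^2\sigma_R-\varphi)\geq-2$ and $\Delta_{\omega_0}(R^2\sigma_R+\varphi)\geq0$. So by \eqref{MP2} and the maximum principle,
\[
\epsilon\sigma_R-C\leq R^{-2}\varphi\leq C-\sigma_R\quad\text{on }X_{5R}.
\]
Dilate the coordinates by $R$. By Lemmas \ref{annulus} and \ref{decay}, $R^{-2}\omega$ subconverges smoothly on $\CC^2\setminus\{0\}$ to $dd^c\Phi$, where $\Phi-|z|^2\to0$ at infinity. The function $\Phi$ is bounded below, so it extends to a locally bounded psh function on $\CC^2$.

We claim that, for fixed $K\geq 5$,
\begin{equation}\label{smallsource}
\int_{X_{KR}}|\Delta_\omega F|\,\omega^2\leq C\int_{X_{KR}}r^{-3}\omega_0\wedge\omega=o(R^2).
\end{equation}
The region $r\geq\delta R$ contributes $O(R)$, for each fixed $\delta$. By \eqref{omX}, the region $X_{\delta R}$ contributes at most $C\int_{\{r=\delta R\}}d^c\rho\wedge\omega$. Divided by $R^2$, this converges to a fixed multiple of $\int_{\{|z|=\delta\}}d^c\log|z|^2\wedge dd^c\Phi$. As $\delta\to0$, the last integral tends to a multiple of the Lelong number of $\Phi$, which is zero. This proves \eqref{smallsource}.

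Outside $X_{KR}$ we have $|F|\leq C_1K^{-2}$. Let $v=\min\{(|F|-C_1K^{-2})_+,1\}$. By \eqref{smallsource}, its Dirichlet integral for the metric $R^{-2}\omega$ tends to zero. So the limit of $v$ vanishes. Since $K$ is arbitrary, the limit of $F$ vanishes too. Thus $(dd^c\Phi)^2=\oE^2$ on $\CC^2$, and $\Phi=|z|^2$ by the comparison principle. This contradicts \eqref{nontriv}.
\end{proof}

\subsection{Proof of Theorem \ref{nonmin}}
By Proposition \ref{sobR}, one number $R$ is admissible for all $i$. As in its proof, $X_{10R}$ has bounded volume. Choose $\chi\in\cP$ with class $\kappa_\infty$. By (F2) and Lemma \ref{decay}, $\omega_i=\chi+\theta_i+dd^c\varphi_i$, where $\theta_i\to0$ and $\varphi_i$ is bounded on $\partial X_{10R}$. For large $i$ we have $\chi+\theta_i\geq\frac12\chi$. Then $\Delta_{\omega_i}\varphi_i\leq2$ and $\Delta_\chi\varphi_i\geq-C$, so $\varphi_i$ is bounded on $X_{10R}$.

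The proof of Lemma \ref{conv} now applies on $X_{10R}$, with $\psi'=0$ and with \eqref{MP2} in place of \eqref{MP}. Lemma \ref{decay} gives the convergence at infinity. \qed

\section{Examples}\label{examples}

In this section we prove Theorem \ref{collapse}.

\subsection{Affine bundles}
Write $n=a+b$ with $a,b\geq2$. For $t\geq0$, glue two copies of $\CC^2$ by
\[
z'=1/z,\qquad w'=z^nw-tz^a .
\]
The result is an affine bundle $\pi:X\to\PP^1$. For $t=0$ it is $\oo(-n)$, with $z=x_2/x_1$ and $w=x_1^n$ in terms of linear coordinates $x_1,x_2$ on $\CC^2$. The group $\CC^*$ acts by
\[
(z,w)\mapsto(\lambda z,\lambda^{-b}w),\qquad(z',w')\mapsto(\lambda^{-1}z',\lambda^aw').
\]
The fixed points are the two origins $p_1$ and $p_2$. They lie on the fibers $Z_1=\{z=0\}$ and $Z_2=\{z'=0\}$. The holomorphic function $y=z^bw=z'^aw'+t$ is invariant. It equals $0$ on $Z_1$ and $t$ on $Z_2$, and its level sets for all other values are single $\CC^*$-orbits.

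The smooth section $\Sigma=\{w=tz^{-b}(1-\zeta(|z|))\}$ is $S^1$-invariant. Taking it as the zero section identifies $X$ with $\oo(-n)$, equivariantly for $S^1$. The complex structures then satisfy $J_t-J_0=O'(tr^{-n})$, and $y=x_1^ax_2^b+O(1)$.

LeBrun's SFK metric on $\oo(-n)$ \cite{Le} has the form $c\,\pi^*\omega_{FS}+dd^c_{J_0}G$, with $G=r^2+O'(\log r)$. Since $\pi$ is holomorphic for every $J_t$, the form $c\,\pi^*\omega_{FS}+dd^c_{J_t}G$ is K\"ahler for small $t$, and differs from LeBrun's by $O'(tr^{-n})$. At $t=0$, the linearized scalar curvature operator $C^{4,\alpha}_{2-\mu}\to C^{0,\alpha}_{-2-\mu}$ is onto \cite{AP,HV1}. By the implicit function theorem, for some small $t>0$ there is an SFK metric $g_0$ on $(X,J_t)$ that is ALE of order $\mu$ in these coordinates. Fix this $t$.

A compact curve in $X$ would be $\CC^*$-invariant and would join $p_1$ to $p_2$. Since $y(p_1)\neq y(p_2)$, there is none. Hence $X$ is Stein, and $\KK=H^2(X,\RR)$ by \cite[Remark 6.1]{HV2}. By Corollary \ref{exist}, every class $\kappa$ contains an SFK metric $g_\kappa\in\cP$. The circle acts by Euclidean isometries at infinity, so it preserves $\cP$. Cohomologous SFK metrics in $\cP$ coincide \cite{Y}, so $g_\kappa$ is $S^1$-invariant.

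Let $H$ be a moment map for $g_\kappa$, with the sign for which $H$ increases with $|\lambda|$ along the orbits. Its only critical points are $p_1$ and $p_2$, and both are saddles. On $Z_1$ it decreases from $H(p_1)$ to $-\infty$. On $Z_2$ it increases from $H(p_2)$ to $+\infty$. Also
\[
\ell:=H(p_1)-H(p_2)=-\frac1{2\pi}\int_\Sigma\kappa .
\]
So when $\ell>0$, each level between $H(p_2)$ and $H(p_1)$ meets both $Z_1$ and $Z_2$.

\subsection{Completion of proof of Theorem \ref{collapse}}
Suppose that $\ell_i\to\infty$ while the Sobolev constants stay bounded. By Proposition \ref{sobR}, $R_i=C\sqrt{\ell_i}$ is admissible for a fixed $C$. Let $g_i=R_i^{-2}g_{\kappa_i}$ and $y_i=R_i^{-n}y$.

By Lemma \ref{decay}, the $g_i$ are uniformly ALE outside $X_{5R_i}$. The sets $X_{10R_i}$ have bounded volume, and hence bounded diameter. The $L^2$ norm of the curvature is determined by the topology. So the compactness theorem of Tian and Viaclovsky \cite{TV1,TV2} applies, in the form \cite[Lemma 2.10]{HV2}. A subsequence converges to an ALE SFK orbifold $X_\infty$, in the pointed Gromov--Hausdorff sense and smoothly away from a finite set $Q$.

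The Killing fields of the action converge on the end. A Killing field is determined by its $1$-jet at one point, so they converge on the connected set $X_\infty\setminus Q$, and the limit extends across $Q$. After adding constants, the moment maps $H_i$ of $g_i$ converge on $X_\infty\setminus Q$ to a function $H_\infty$ that is continuous on $X_\infty$. Since $H_i$ has no local extrema, the convergence is also uniform near $Q$. The $y_i$ are locally bounded by the maximum principle. They subconverge on $X_\infty\setminus Q$ to a holomorphic function $y_\infty$, equal to $x_1^ax_2^b$ on the end.

The difference $H_i(p_1)-H_i(p_2)$ is a positive constant. Choose a regular value $c\notin H_\infty(Q)$ of $H_\infty$, strictly between the limits of $H_i(p_2)$ and $H_i(p_1)$. The level sets $\{H_i=c\}$ stay away from $Q$, so they converge smoothly, together with their circle actions. Pick $q_i\in Z_1$ and $q_i'\in Z_2$ on these levels. By the uniform asymptotics these points remain in a bounded region. So they subconverge to points $q,q'\notin Q$, with $y_\infty(q)=y_\infty(q')=0$.

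Suppose that $q$ and $q'$ lie on different circle orbits. By Hurwitz's theorem, for large $i$ the function $y_i$ takes one and the same value, different from $0$ and $tR_i^{-n}$, at points close to $q$ and to $q'$. A short motion along the $\CC^*$-orbits puts both points on $\{H_i=c\}$. They still lie on different circle orbits. But they lie on a single $\CC^*$-orbit, along which $H_i$ is strictly increasing in $|\lambda|$. This is a contradiction.

So $q$ and $q'$ lie on the same orbit. After rotating $q_i'$, we have $d_{g_i}(q_i,q_i')\to0$, while the convexity radius at $q_i$ stays bounded below. Let $\lambda_1=e^{2\pi\sqrt{-1}/b}$ and $\lambda_2=e^{2\pi\sqrt{-1}/a}$. Because $a,b\geq2$, each $Z_j$ is a connected component of the fixed set of $\lambda_j$.

The points $\lambda_1^kq_i'$ all lie on $Z_2$ and are close to $q_i$. Their Riemannian center of mass $x$ is therefore fixed by both $\lambda_1$ and $\lambda_2$. The unique shortest geodesic from $q_i$ to $x$ is fixed by $\lambda_1$, so $x\in Z_1$. The one from $q_i'$ to $x$ is fixed by $\lambda_2$, so $x\in Z_2$. But $Z_1\cap Z_2=\emptyset$. \qed

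\section{Conclusion}

For a fixed minimal surface, Theorem \ref{main} describes every degeneration with bounded class. For unbounded classes, Corollary \ref{res} and Theorem \ref{collapse} show that the Sobolev constant may or may not stay bounded.

Two questions are not settled here. First, $C_S$ is scale invariant, while the volume ratio in \cite{HV2} only involves balls of radius less than $1$. We have bounded that ratio from below on bounded sets of classes, and on the whole cone for minimal resolutions. We do not know whether it is bounded below on the whole cone for the surfaces of Section \ref{examples}. Second, among the manifolds $\oo(-n)$, a Sobolev bound for all complex structures and all classes holds exactly when $\mathcal C(X)>0$. We do not know whether the same is true for the other minimal ALE surfaces.

\end{document}
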